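\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title[A fully polynomial domination scheme]{A fully polynomial domination scheme for assignment problems of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm which, for any instance of the quadratic assignment problem and any $\eps>0$, finds a solution that is beaten by at most an $\eps$ proportion of all solutions. Its running time is polynomial in the size of the instance and in $1/\eps$. The same holds whenever the cost is a polynomial of bounded degree in the entries of one or more permutation matrices. In particular, domination ratio $1-n^{-k}$ can be achieved in polynomial time for every fixed $k$. For the quadratic assignment problem this is best possible unless $\mathrm{FPT}=\mathrm{W}[1]$. For the travelling salesman problem with arbitrary weights it answers a question of K\"uhn, Osthus and Patel. Within the same time bound we estimate the proportion of solutions below any given cost, with additive error $\eps$. Our main tool is a shuffle of constant depth which polynomials of bounded degree cannot distinguish from a uniformly random permutation.
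\end{abstract}

\maketitle

\section{Introduction}

Problems such as the travelling salesman problem and the quadratic assignment problem admit no useful approximation ratio when their weights are arbitrary, unless $P=NP$. One can still ask how the output of an algorithm ranks among all solutions. This is the subject of \emph{domination analysis}, introduced by Glover and Punnen~\cite{GP}. An algorithm has \emph{domination ratio at least $1-\eps$} if, on every instance, at most an $\eps$ proportion of the solutions are strictly better than its output.

Random sampling provides a natural benchmark: the best of $O(1/\eps)$ random solutions is likely to be among the best $\eps$ proportion. We show that, for a wide class of problems, a deterministic algorithm meets this benchmark for every $\eps$, up to a polynomial change in the running time. All algorithms in this paper are deterministic.

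\subsection{Assignment problems of bounded degree}

Let $S_n$ be the group of permutations of $[n]:=\{1,\dots,n\}$ and let $\Omega:=S_{n_1}\times\dots\times S_{n_r}$. The \emph{coordinates} of $x=(x_1,\dots,x_r)\in\Omega$ are the values $x_j(i)$. A function $f:\Omega\to\mathbb{R}$ has \emph{degree at most $d$} if it is a sum of terms, each depending on at most $d$ coordinates. Equivalently, $f$ is a polynomial of degree at most $d$ in the entries of the $r$ permutation matrices.

The \emph{assignment problem of degree $d$} asks us to minimise such a function. An instance consists of $n_1,\dots,n_r$, written in unary, and of the monomials of $f$, with integer coefficients written in binary. We write $L$ for its length. The degree $d$ is fixed, but $r$ is arbitrary. Here are some examples.
\begin{itemize}
\item The \emph{quadratic assignment problem} (QAP) has $\Omega=S_n$ and $f(x)=\sum_{i,j}c(i,j,x(i),x(j))$. It includes linear ordering, linear arrangement and graph bisection.
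\item The \emph{travelling salesman problem} (TSP) and its asymmetric version (ATSP) have $f(x)=\sum_i w(x(i),x(i+1))$, with indices modulo $n$. Every tour arises from the same number of permutations, so proportions of tours and of permutations agree.
\item The axial $k$-index assignment problem has $r=d=k-1$.
\item Weighted Max-Cut and Max-$d$-SAT arise when every $n_j$ equals $2$.
\end{itemize}

\subsection{Assignment problems and combinatorial dominance}

Gutin and Yeo~\cite{GY02} gave polynomial-time algorithms with domination ratio $1/(n-1)$ for ATSP and, when $n$ is a prime power, $1/(n(n-1))$ for QAP. (See \cite{KOP} for earlier work on TSP, and \cite{CP} for bipartite variants of QAP.) Alon, Gutin and Krivelevich~\cite{AGK} obtained a ratio bounded away from zero for Max-Cut and Max-$d$-SAT. A Hamilton decomposition theorem of K\"uhn and Osthus~\cite{KO}, combined with \cite{GY01}, gives ratio $1/2-o(1)$ for ATSP. K\"uhn, Osthus and Patel~\cite{KOP} achieved ratio $1-6n^{-1/28}$ for TSP with weights in $\{0,1\}$, and asked whether $1-o(1)$ is possible for arbitrary weights. Our main result is the following.

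\begin{thm}\label{thm:main}
For every $d$ there is an algorithm which, given an instance $f$ of the assignment problem of degree $d$ and $\eps\in(0,1/2]$, runs in time $(L/\eps)^{O_d(1)}$ and outputs $x^*\in\Omega$ such that
\[
|\{x\in\Omega: f(x)<f(x^*)\}|\le\eps|\Omega|.
\]
\end{thm}

\begin{cor}\label{cor:main}
For every fixed $k$, each of QAP, TSP and ATSP with arbitrary rational weights has a polynomial-time algorithm with domination ratio at least $1-n^{-k}$.
\end{cor}

For QAP, the exponent $k$ cannot be allowed to grow, however slowly.

\begin{thm}\label{thm:hard}
Let $h:\mathbb{N}\to\mathbb{N}$ be computable, non-decreasing and unbounded. Unless $\mathrm{FPT}=\mathrm{W}[1]$, no polynomial-time algorithm has domination ratio at least $1-n^{-h(n)}$ on all instances of QAP with weights in $\{0,1\}$.
\end{thm}

We do not claim that Corollary~\ref{cor:main} is optimal for TSP. One of the hardness results for TSP in \cite{KOP} assumes the Exponential Time Hypothesis, of which refutations have recently been announced. These are not known to affect the assumption $\mathrm{FPT}\ne\mathrm{W}[1]$; see \cite{KPSXZ}.

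\subsection{Combinatorial dominance and approximate counting}

We deduce Theorem~\ref{thm:main} from a counting result, which also estimates the rank of a solution produced by any other heuristic.

\begin{thm}\label{thm:count}
For every $d$ there is an algorithm which, given an instance $f$ of the assignment problem of degree $d$, an integer $\theta$ and $\eps\in(0,1/2]$, computes $|\{x\in\Omega:f(x)\le\theta\}|/|\Omega|$ with additive error at most $\eps$ in time $(L/\eps)^{O_d(1)}$. Here $L$ includes the length of $\theta$.
\end{thm}

The error has to be additive, since for $d\ge2$ it is NP-hard to decide whether this proportion is zero. The corresponding problem on the Boolean cube has been studied extensively. For $d=1$ it has a fully polynomial approximation scheme~\cite{GKM}. For fixed $d\ge2$, the generator of Meka and Zuckerman~\cite{MZ} gives time $n^{\mathrm{poly}(1/\eps)}$, and De and Servedio~\cite{DS} obtained time $O_{d,\eps}(1)\,\mathrm{poly}(n^d)$.

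These results concern independent variables, and this is also the easier part of our proof. The main difficulty is that a random permutation cannot be generated locally from independent variables. Indeed, Alekseev, G\"o\"os, Myasnikov, Riazanov and Sokolov~\cite{AGMRS} showed that if each value $x(i)$ is obtained by inspecting a bounded number of independent symbols from $[n]$, then $x$ has total variation distance $1-o(1)$ from a uniform permutation. We construct a local shuffle which nevertheless looks uniform to every polynomial of degree $d$ (Theorem~\ref{thm:network}). Its depth depends on neither $n$ nor $\eps$, and this is what makes the running time fully polynomial.

Several earlier ideas enter the proof. We repeatedly simplify a polynomial by applying the Cauchy--Schwarz inequality and taking differences, as in the generators of Bogdanov and Viola~\cite{BV}, Lovett~\cite{Lov} and Viola~\cite{Vio} for polynomials over finite fields. Our shuffle is built on a variant of H\aa stad's square lattice shuffle~\cite{Has}. In analysing it we treat small and large representations of $S_n$ separately, as in the work of Kassabov~\cite{Kas}.

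\subsection{Organisation of the paper}

Section~\ref{sec:prelim} contains notation and a standard construction of expanders. In Section~\ref{sec:alg} we give an algorithm for independent variables. Section~\ref{sec:mix} contains a mixing estimate, which we use in Section~\ref{sec:net} to construct the shuffle. We prove Theorems~\ref{thm:count} and~\ref{thm:main} in Section~\ref{sec:main}, and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}. Section~\ref{sec:conc} states an open problem.

\section{Preliminaries}\label{sec:prelim}

We may always assume that $1/\eps$ is an integer. Write $\ee(t):=\exp(2\pi\mathrm{i}t)$ and $(n)_k:=n(n-1)\cdots(n-k+1)$. A \emph{phase of degree $d$} is a function $\ee(f)$, where $f$ is real and has degree at most $d$.

A \emph{list} is a finite non-empty multiset, and we identify it with the distribution of a uniformly chosen member. Permutations are multiplied by $(\sigma\tau)(i)=\sigma(\tau(i))$. For distributions $\alpha,\beta$ on $S_n$, we write $\alpha\beta$ for the distribution of the product of independent samples, and $\alpha[F]$ for the expectation of $F$ under $\alpha$. For $U\subseteq[n]$, let $S_U$ be the group of permutations fixing every point outside $U$, and let $\mu_U$ be the uniform distribution on $S_U$. Put $\mu:=\mu_{[n]}$. We say that $\alpha$ \emph{fools $F$ with error $\eps$} if $|\alpha[F]-\mu[F]|\le\eps$.

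For a unitary representation $\rho$, put $\rho(\alpha):=\E_{\sigma\sim\alpha}\rho(\sigma)$. A list $\nu$ of elements of $S_U$ is \emph{$\gamma$-expanding} if $\|\rho(\nu)-\rho(\mu_U)\|\le\gamma$ for every unitary representation $\rho$ of $S_U$, where the norm is the operator norm. We use this in two ways. First, if $F:S_n\to\mathbb{C}$ satisfies $|F|\le1$, then the action of $S_U$ by right translation gives
\begin{equation}\label{eq:exp1}
\E_{x\sim\mu}\bigl|\E_{\sigma\sim\nu}F(x\sigma)-\E_{\sigma\sim\mu_U}F(x\sigma)\bigr|^2\le\gamma^2.
\end{equation}
Second, if $U=[n]$ and $\mathbf{i},\mathbf{j}$ are $k$-tuples of distinct points, then the action on such tuples gives
\begin{equation}\label{eq:exp2}
\bigl|\Prob_{\sigma\sim\nu}(\sigma(\mathbf{i})=\mathbf{j})-1/(n)_k\bigr|\le\gamma .
\end{equation}

The next lemma is known (compare \cite{KNR,Kas}). We include a proof by the derandomised squaring of Rozenman and Vadhan~\cite{RV}.

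\begin{lem}\label{lem:expander}
Given a set $U$ of size $q\ge2$ and $\gamma\in(0,1/2]$, we can construct a $\gamma$-expanding list in $S_U$ in time $(q/\gamma)^{O(1)}$.
\end{lem}

\begin{proof}
It suffices to bound $\|\rho(\nu)\|$ for all non-trivial irreducible $\rho$. The list of all $q^2$ transpositions $(i\,j)$, with $(i\,i)$ the identity, satisfies the bound $1-2/q$ by~\cite{DSh}.

Suppose that $\nu=(g_1,\dots,g_s)$ satisfies the bound $b$ and that $s$ is a square. The Margulis--Gabber--Galil graph on $s$ vertices is $8$-regular, and its non-trivial eigenvalues have absolute value at most $5\sqrt2$ (see \cite{HLW}). So for $\eta\le1/8$, a suitable even power of it has degree $\eta^{-O(1)}$ and normalised adjacency matrix $A=(1-\eta)J+\eta A'$, where all entries of $J$ are $1/s$ and $\|A'\|\le1$. Let $\nu'$ list the products $g_ig_j$ over all ordered edges $ij$ of this graph. Its length is again a square. Since
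\[
\langle\rho(\nu')v,w\rangle=\frac1s\sum_{i,j}A_{ij}\langle\rho(g_j)v,\rho(g_i)^*w\rangle,
\]
the list $\nu'$ satisfies the bound $(1-\eta)b^2+\eta$.

While $b>1/4$, take $\eta=1/8$. This multiplies $1-b$ by at least $35/32$, so there are $O(\log q)$ such steps. Afterwards take $\eta=b^2$, which replaces $2b$ by at most $(2b)^2$, and stop when $b\le\gamma$. The two stages multiply the length by $q^{O(1)}$ and $\gamma^{-O(1)}$ respectively.
\end{proof}

\section{An algorithm for independent variables}\label{sec:alg}

In this section the domain is a product $A_1\times\dots\times A_m$ of explicitly given finite sets, with the uniform distribution. A function of degree at most $d$ is again a sum of terms depending on at most $d$ coordinates, and each term is given by its table of values.

\begin{lem}\label{lem:product}
Fix $d$. Given a rational-valued function $f$ of degree at most $d$ on $A_1\times\dots\times A_m$, with input length $L$, we can compute $\E\,\ee(f)$ with error at most $\eps$ in time $(L/\eps)^{O_d(1)}$.
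\end{lem}

We expose the variables one at a time and keep a short list of partial assignments. To keep it short we use the following greedy form of Maurey's sampling argument, also known as kernel herding~\cite{CWS}. A similar compression step is used for deterministic counting by Yin and Zhang~\cite{YZ}.

\begin{prop}\label{prop:greedy}
Let $(v_y)_{y\in Y}$ be a list of unit vectors in a Hilbert space, with mean $\bar v$. Given $N$ and all inner products $\langle v_y,v_{y'}\rangle$ with error at most $\delta$, we can find $y_1,\dots,y_N\in Y$ such that
\[
\Bigl\|\frac1N\sum_{i=1}^Nv_{y_i}-\bar v\Bigr\|^2\le8\delta+\frac4N,
\]
in time polynomial in $N$ and the input length.
\end{prop}

\begin{proof}
Put $u_y:=v_y-\bar v$. We know each $\langle u_y,u_{y'}\rangle$ with error at most $4\delta$. Having chosen $y_1,\dots,y_i$, put $s_i:=u_{y_1}+\dots+u_{y_i}$ and choose $y_{i+1}=y$ to minimise our estimate of $\operatorname{Re}\langle s_i,u_y\rangle$. The true values have mean zero and the estimates have error at most $4i\delta$. So the chosen true value is at most $8i\delta$, and
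$\|s_{i+1}\|^2\le\|s_i\|^2+16i\delta+4$. Summing gives $\|s_N\|^2\le8N^2\delta+4N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
We use induction on $d$, the case $d=0$ being trivial. For $y\in A_1\times\dots\times A_j$, let $v_y$ be the function $z\mapsto\ee(f(y,z))$. This is a unit vector in $L^2(A_{j+1}\times\dots\times A_m)$, and
\[
\langle v_y,v_{y'}\rangle=\E_z\,\ee\bigl(f(y,z)-f(y',z)\bigr).
\]
Terms of $f$ which involve only $z$ cancel here. Every other term involves at most $d-1$ coordinates of $z$. So we can estimate these inner products by induction.

Put $\delta:=\eps^2/(64m^2)$ and $N:=\lceil32m^2/\eps^2\rceil$. Let $Y_0$ consist of the empty assignment. For $j=1,\dots,m$, do the following.
\begin{enumerate}
\item[1.] Form the list $Y_j':=Y_{j-1}\times A_j$.
\item[2.] Compute $\langle v_y,v_{y'}\rangle$ with error at most $\delta$ for all $y,y'\in Y'_j$.
\item[3.] Apply Proposition~\ref{prop:greedy} to $Y'_j$ to obtain a list $Y_j$ of length $N$.
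\end{enumerate}
Finally, output the mean of $\ee(f)$ over $Y_m$, computed with error at most $\eps/2$.

For a list $Y$ put $\Phi(Y):=\E_{y\in Y}\langle v_y,1\rangle$. Then $\Phi(Y_0)=\E\,\ee(f)$ and $\Phi(Y_j')=\Phi(Y_{j-1})$. Moreover
$|\Phi(Y_j)-\Phi(Y'_j)|\le\sqrt{8\delta+4/N}\le\eps/(2m)$. So the output has error at most $\eps$. There are $(L/\eps)^{O(1)}$ recursive calls, each with degree $d-1$, input length $O(L)$ and error $\delta$. The bound on the running time follows.
\end{proof}

\section{Mixing estimates}\label{sec:mix}

Let $B_0$ be a sufficiently large absolute constant, and let $n=B^6$ for an integer $B\ge B_0$. Identify $[n]$ with $[B]\times[B]\times[M]$, where $M:=B^4$. A \emph{row} is obtained by fixing the first coordinate, and a \emph{column} by fixing the second. Let $H_1$ be the group of permutations preserving every row, and $H_2$ the group preserving every column. Let $\mu_1,\mu_2$ be their uniform distributions and put $\kappa:=\mu_1\mu_2$. The aim of this section is the following lemma.

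\begin{lem}\label{lem:mix}
If $\nu$ is a $\gamma$-expanding list in $S_n$, then $\kappa^{36}\nu$ fools every function $F$ satisfying $|F|\le1$ with error $2\gamma$.
\end{lem}

We recall some facts about $S_n$ (see \cite{Dia,Sag}). Its irreducible representations $\rho_\lambda$ are indexed by the partitions $\lambda=(\lambda_1,\lambda_2,\dots)$ of $n$. The dimension $m_\lambda$ of $\rho_\lambda$ is the number of standard tableaux of shape $\lambda$. For every distribution $\alpha$, Plancherel's formula states that
\begin{equation}\label{eq:planch}
n!\sum_\sigma\alpha(\sigma)^2=\sum_\lambda m_\lambda\|\rho_\lambda(\alpha)\|_{\mathrm{HS}}^2 .
\end{equation}
Young's rule has the following two consequences.
\begin{enumerate}
\item[(Y1)] If $\lambda$ has more than $B$ parts, then $\rho_\lambda$ has no non-zero $H_1$-invariant vector, and so $\rho_\lambda(\kappa)=0$.
\item[(Y2)] $\rho_\lambda$ occurs in the space of functions on $k$-tuples of distinct points if and only if $k\ge n-\lambda_1$. In particular, $m_\lambda\le n^{n-\lambda_1}$.
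\end{enumerate}

Our first bound is useful when $m_\lambda$ is large.

\begin{prop}\label{prop:large}
For every $\lambda$ we have $\|\rho_\lambda(\kappa)\|^2\le n^{B^2}/m_\lambda$.
\end{prop}

\begin{proof}
The distribution $\kappa$ is uniform on the set $H_1H_2$, which has size $|H_1||H_2|/|H_1\cap H_2|$. Using $(s/e)^s\le s!\le e\sqrt s\,(s/e)^s$ and $nM=(BM)^2$, we obtain
\[
n!\sum_\sigma\kappa(\sigma)^2=\frac{n!\,(M!)^{B^2}}{((BM)!)^{2B}}\le e\sqrt n\,(e\sqrt M)^{B^2}\le n^{B^2}.
\]
Now apply \eqref{eq:planch}.
\end{proof}

The second bound is useful when $\lambda_1$ is close to $n$.

\begin{prop}\label{prop:small}
Suppose that $k:=n-\lambda_1\ge1$ and $p:=2kB/n\le1$. Then $\|\rho_\lambda(\kappa)\|\le(4p^{1/4})^k$.
\end{prop}

\begin{proof}
By (Y2), we can realise $\rho_\lambda$ on a subspace $V$ of $\ell^2([n]^k)$ whose members vanish on tuples with a repeated entry. Summing over any one coordinate is an equivariant map from $V$ to the functions on $(k-1)$-tuples of distinct points. By (Y2) and Schur's lemma, this map is zero. As $\rho_\lambda(\kappa)$ is a product of two orthogonal projections, it suffices to bound $|\langle\varphi,\psi\rangle|$ for unit vectors $\varphi,\psi\in V$ which are invariant under $H_1$ and $H_2$ respectively.

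For $a\in[k]$, let $P_a$ be the operator which averages the $a$th coordinate over its row. For $J\subseteq[k]$ put $P_J:=\prod_{a\in J}P_a$ and $Q_J:=\prod_{a\in J}(I-P_a)$. Define $P'_a$ and $Q'_J$ in the same way using columns. All of these are commuting orthogonal projections.

\medskip\noindent
\textbf{Claim.} \emph{Both $\|Q_J\varphi\|$ and $\|Q'_J\psi\|$ are at most $(2p^{1/4})^{|J|}$.}

\smallskip\noindent
By symmetry it suffices to consider $\varphi$. Given a tuple $z$ of distinct points, choose $z'_a$ uniformly from the row of $z_a$, independently for $a\in J$. For $T\subseteq J$, obtain $z^T$ from $z$ by replacing $z_a$ with $z_a'$ for all $a\in T$. If $z^T$ has distinct entries then $\varphi(z^T)=\varphi(z)$ by invariance, and otherwise $\varphi(z^T)=0$. Thus
\begin{equation}\label{eq:alt}
\|Q_J\varphi\|^2=\langle Q_J\varphi,\varphi\rangle=\sum_z|\varphi(z)|^2\;\E_{z'}\sum_{T\subseteq J}(-1)^{|T|}\one[z^T\text{ has distinct entries}].
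\end{equation}
Call $a\in J$ \emph{isolated} if $\{z_a,z'_a\}$ contains no $z_b$ or $z'_b$ with $b\ne a$. If some $a$ is isolated, then pairing $T$ with $T\triangle\{a\}$ shows that the inner sum vanishes.

Say that $a\in J$ \emph{collides} if $z'_a=z_b$ for some $b\ne a$, or $z_a'=z'_b$ for some $b<a$. Given the earlier $z_b'$, this has probability at most $p$. The sets $\{z_a,z'_a\}$ of the non-colliding indices are pairwise disjoint. If such an index is not isolated, then its set contains $z'_b$ for some colliding $b$. So if no index is isolated, at least $|J|/2$ indices collide. This has probability at most $2^{|J|}p^{|J|/2}$. The inner sum in \eqref{eq:alt} has absolute value at most $2^{|J|}$, and the claim follows.

\medskip
Every row meets every column in $M$ points, so $P'_aP_a$ averages the $a$th coordinate over all of $[n]$. Hence $P'_aP_a\varphi=0$. Writing $\bar J:=[k]\setminus J$, we see that $Q'_{\bar J}$ fixes $P_{\bar J}Q_J\varphi$. Since $\varphi=\sum_JP_{\bar J}Q_J\varphi$, the claim gives
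\[
|\langle\varphi,\psi\rangle|=\Bigl|\sum_J\langle P_{\bar J}Q_J\varphi,Q'_{\bar J}\psi\rangle\Bigr|\le2^k(2p^{1/4})^k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Let $g$ be the density of $\kappa^{36}$ with respect to $\mu$. By \eqref{eq:planch},
\[
\mu[g^2]\le\sum_\lambda m_\lambda^2\|\rho_\lambda(\kappa)\|^{72}.
\]
The trivial representation contributes $1$. By (Y1) we need only consider partitions with at most $B$ parts, and there are at most $(n+1)^B$ of these.

If $m_\lambda\ge n^{2B^2}$, then $\|\rho_\lambda(\kappa)\|^2\le m_\lambda^{-1/2}$ by Proposition~\ref{prop:large}. So $\lambda$ contributes at most $n^{-2B^2}$, and all such partitions together contribute at most $1$.

Suppose instead that $m_\lambda<n^{2B^2}$ and $k:=n-\lambda_1\ge1$. The shape $\lambda$ contains a $2\times\lambda_2$ rectangle. So $m_\lambda$ is at least the $\lambda_2$th Catalan number, which is at least $2^{\lambda_2-1}$. Hence $k\le B\lambda_2\le13B^3\log_2B$. In Proposition~\ref{prop:small} we therefore have $p\le26B^{-2}\log_2B$, and so $4p^{1/4}\le B^{-1/4}=n^{-1/24}$. Thus $\lambda$ contributes at most $n^{2k}n^{-3k}=n^{-k}$. There are at most $2^k$ partitions for each $k$, so these also contribute at most $1$ in total.

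We have shown that $\mu[g^2]\le3$. Since
\[
(\kappa^{36}\nu)[F]-\mu[F]=\E_{x\sim\mu}\,g(x)\bigl(\E_{\sigma\sim\nu}F(x\sigma)-\mu[F]\bigr),
\]
the lemma follows from \eqref{eq:exp1} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Networks of constant depth}\label{sec:net}

A \emph{layer} on $[n]$ consists of a partition of $[n]$ and, for each part $U$, a list of elements of $S_U$. It generates a random permutation by choosing one member of each list independently and multiplying them. A \emph{network of depth $D$} is a sequence of $D$ layers. We identify it with the distribution of the product of the $D$ independent permutations that they generate.

\begin{thm}\label{thm:network}
For every $d$ there exists $D$ such that the following holds. Given $n$ and $\eps\in(0,1/2]$, we can construct in time $(n/\eps)^{O_d(1)}$ a network of depth $D$ on $[n]$ which fools every phase of degree $d$ on $S_n$ with error $\eps$.
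\end{thm}

Until the proof of this theorem, we continue to assume that $n=B^6$ with $B\ge B_0$. The idea is to start with the distribution in Lemma~\ref{lem:mix} and to replace the uniform shuffle of each row or column $U$ by an expanding list. By \eqref{eq:exp1}, this has little effect if the preceding permutation $x$ is uniform. But the left side of \eqref{eq:exp1} involves only the functions $F(x\sigma)\overline{F(x\sigma')}$ with $\sigma,\sigma'\in S_U$, so it suffices that $x$ fools these. They are simpler than $F$, because all terms that avoid $U$ cancel. The next definition measures this progress.

\begin{defn}
Let $K\ge1$ and $t\ge0$ be integers. A \emph{$K$-grading} is a function $\omega:[n]\to\{0,1,2,\dots\}$ whose level sets $W_\ell:=\{i:\omega(i)\le\ell\}$ satisfy
\[
|W_\ell|\le KB^{\ell/2}\qquad\text{for all }\ell\ge0.
\]
Let $\cF(t,K)$ consist of all functions $F=\ee(\sum_{S\in\mathcal S}f_S)$ on $S_n$ such that each $f_S(x)$ is real and depends only on $x|_S$, and some $K$-grading satisfies $\omega(S):=\sum_{i\in S}\omega(i)\le t$ for all $S\in\mathcal S$. We call $F$ \emph{split} if, in addition, each $S\in\mathcal S$ is either contained in $W_0$ or disjoint from it.
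\end{defn}

The classes $\cF(t,K)$ increase with $K$. Taking $\omega\equiv12$ shows that every phase of degree $d$ lies in $\cF(12d,1)$. If $F\in\cF(t,K)$ and $\tau\in S_n$, then $x\mapsto F(x\tau)$ lies in $\cF(t,K)$, with level sets $\tau(W_\ell)$, and it is split if $F$ is.

\begin{prop}\label{prop:split}
Every $F\in\cF(t,K)$ is a linear combination of split members of $\cF(t,K)$, with coefficients whose absolute values sum to at most $n^K$.
\end{prop}

\begin{proof}
Extend each $f_S$ arbitrarily to $[n]^S$. For each of the at most $n^K$ injections $\iota:W_0\to[n]$, let $\chi_\iota$ be the indicator of the event $x|_{W_0}=\iota$, and obtain $F_\iota$ by substituting $\iota$ for $x|_{W_0}$ in every term. Then
\[
F=\sum_\iota\chi_\iota F_\iota=\frac12\sum_\iota\bigl(F_\iota-\ee(\chi_\iota/2)F_\iota\bigr),
\]
and both $F_\iota$ and $\ee(\chi_\iota/2)F_\iota$ are split, with the original grading.
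\end{proof}

\begin{prop}\label{prop:diff}
Let $t\ge1$ and let $F\in\cF(t,K)$ be split, with level sets $W_\ell$. Suppose that $U\subseteq[n]$ and an integer $K'$ satisfy $|U\cap W_{\ell+1}|\le K'B^{\ell/2}$ for all $\ell\ge0$. Then for all $\sigma,\sigma'\in S_U$, the function $x\mapsto F(x\sigma)\overline{F(x\sigma')}$ lies in $\cF(t-1,K+2K')$.
\end{prop}

\begin{proof}
The terms with $S\cap U=\emptyset$ cancel. Each remaining term depends only on the restriction of $x$ to $\sigma(S)$ or to $\sigma'(S)$, where $S$ meets $U$. Put $\omega'(i):=\omega(i)$ for $i\notin U$, and
\[
\omega'(i):=\max\bigl\{0,\ \min\{\omega(\sigma^{-1}(i)),\omega(\sigma'^{-1}(i))\}-1\bigr\}\qquad\text{for }i\in U.
\]
Then $\omega'(\sigma(i))\le\omega(i)$ for all $i$, with strict inequality if $i\in U\setminus W_0$. If $S\subseteq W_0$, it follows that $\omega'(\sigma(S))=0$. If $S$ meets $U$ and is disjoint from $W_0$, it follows that $\omega'(\sigma(S))\le t-1$. The same holds for $\sigma'$. Finally, the $\ell$th level set of $\omega'$ is contained in
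$W_\ell\cup\sigma(U\cap W_{\ell+1})\cup\sigma'(U\cap W_{\ell+1})$. So $\omega'$ is a $(K+2K')$-grading.
\end{proof}

We ensure the hypothesis on $U$ by moving the level sets with an expanding list.

\begin{prop}\label{prop:spread}
Let $k\ge1$ be an integer, and choose $a$ from an $n^{-k}$-expanding list in $S_n$. If $U,W\subseteq[n]$ and $|U|=n/B$, then
\[
\Prob\bigl(|U\cap a(W)|>|W|/\sqrt B+k\bigr)\le2B^{-k/2}.
\]
\end{prop}

\begin{proof}
We may assume that $k\le|W|$. Put $X:=|U\cap a(W)|$. By \eqref{eq:exp2}, any $k$ distinct points are all mapped into $U$ with probability at most $(|U|)_k\,(1/(n)_k+n^{-k})\le2B^{-k}$. So $\E(X)_k\le2(|W|/B)^k$. On the event in question we have $(X)_k\ge(|W|/\sqrt B)^k$. Now apply Markov's inequality.
\end{proof}

\begin{lem}\label{lem:induct}
Fix $t\ge0$. For every integer $K\ge1$, we can construct in time $n^{O_t(K)}$ a network of depth $73t+1$ which fools every member of $\cF(t,K)$ with error $n^{-K}$.
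\end{lem}

\begin{proof}
We use induction on $t$. A member of $\cF(0,K)$ depends on at most $K$ coordinates. So by \eqref{eq:exp2}, a single layer consisting of an $n^{-2K}$-expanding list in $S_n$ deals with $t=0$.

Let $t\ge1$, and put
\[
\eta:=n^{-2K-1},\qquad k:=12(2K+1),\qquad\gamma:=n^{-k},\qquad K^*:=3K+2k.
\]
Then $B^{-k/2}=\eta$, $\gamma\le\eta$ and $n^{-K^*}\le\eta^2$. Let $\alpha$ be the network given by induction for $t-1$ and $K^*$. Use Lemma~\ref{lem:expander} to construct a $\gamma$-expanding list $\nu$ in $S_n$, and a $\gamma$-expanding list $\nu_U$ in $S_U$ for every row or column $U$. The lists for the rows form a layer $\nu_1$, and those for the columns form a layer $\nu_2$. Our network is
\[
\beta:=\alpha\,(\nu_1\nu_2)^{36}\,\nu .
\]
Its depth is $73t+1$. As $k,K^*=O(K)$, it can be constructed in the stated time.

Let $F\in\cF(t,K)$ be split, with level sets $W_\ell$. We pass from $\beta$ to $\alpha\kappa^{36}\nu$ in $72B$ steps, each of which replaces one factor $\nu_U$ by $\mu_U$.

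\medskip\noindent
\textbf{Claim.} \emph{Each step changes the expectation of $F$ by at most $43\eta$.}

\smallskip\noindent
Put $\xi:=\nu_U-\mu_U$, so that $\sum_\sigma|\xi(\sigma)|\le2$. Up to sign, the change is
\[
\E\sum_{\sigma\in S_U}\xi(\sigma)F(yu\sigma va),
\]
where $y\sim\alpha$ and $a\sim\nu$, and $u$ and $v$ are the products of the remaining factors to the left and to the right of the one being replaced. The permutations $y,u,v,a$ are independent. Fix $u$ and $v$. Call $a$ \emph{good} if
\[
|U\cap va(W_{\ell+1})|\le(K+k)B^{\ell/2}\qquad\text{for all }\ell\ge0.
\]
Since $|U|=B^5$, this is automatic for $\ell\ge10$. For $\ell\le9$ we apply Proposition~\ref{prop:spread} to $v^{-1}(U)$ and $W_{\ell+1}$. It follows that $a$ is good with probability at least $1-20\eta$. So the other choices of $a$ contribute at most $40\eta$.

Now fix a good $a$. Put $G(x):=F(xva)$ and $\varphi(x):=\sum_\sigma\xi(\sigma)G(x\sigma)$. We must bound $|\E_y\varphi(yu)|$. We have
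\[
|\varphi(xu)|^2=\sum_{\sigma,\sigma'\in S_U}\xi(\sigma)\xi(\sigma')\,G(xu\sigma)\overline{G(xu\sigma')}.
\]
The function $G$ is split, with level sets $va(W_\ell)$. By Proposition~\ref{prop:diff} with $K'=K+k$, followed by a right translation by $u$, each function $x\mapsto G(xu\sigma)\overline{G(xu\sigma')}$ lies in $\cF(t-1,K^*)$. So $\alpha$ fools $|\varphi(xu)|^2$ with error $4n^{-K^*}$. For uniform $x$, the mean of $|\varphi(xu)|^2$ is at most $\gamma^2$ by \eqref{eq:exp1}. Hence
\[
|\E_y\varphi(yu)|^2\le\E_y|\varphi(yu)|^2\le\gamma^2+4n^{-K^*}\le5\eta^2 .
\]
Thus the good choices of $a$ contribute at most $3\eta$, and the claim follows.

\medskip
Applying Lemma~\ref{lem:mix} to $x\mapsto F(yx)$ for each fixed $y$, we see that $\alpha\kappa^{36}\nu$ fools $F$ with error $2\gamma$. So $\beta$ fools $F$ with error $(72\cdot43B+2)\eta\le n^{-2K}$. By Proposition~\ref{prop:split}, it fools every member of $\cF(t,K)$ with error $n^{-K}$.
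\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
If $n<B_0^6$, use the list of all permutations. If $n=B^6$ with $B\ge B_0$, apply Lemma~\ref{lem:induct} with $t=12d$ and the least $K$ such that $n^{-K}\le\eps$. Since $n^K\le n/\eps$, the theorem holds for all sixth powers.

By Hilbert's solution of Waring's problem~\cite{Hil}, every $n$ is a sum of $g=O(1)$ positive sixth powers $q_1,\dots,q_g$. We can find them by exhaustive search. Partition $[n]$ into sets $V_j$ of size $q_j$, and let $H:=\prod_jS_{V_j}$. The double coset $H\tau H$ is determined by the matrix $T_{ij}:=|V_i\cap\tau(V_j)|$ and has size $(\prod_jq_j!)^2/\prod_{i,j}T_{ij}!$. There are at most $(n+1)^{g^2}$ such matrices, so in polynomial time we can find a representative and the size of every double coset. Choose a representative $\tau$ with probability proportional to this size, and choose $h,h'\in H$ uniformly, all independently. Then $h\tau h'$ is uniform in $S_n$.

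By rounding the probabilities, replace the distribution of $\tau$ by a list of length $n^{O(1)}/\eps$ within total variation distance $\eps/4$ of it. This changes the expectation of a phase $F$ by at most $\eps/2$. Next consider the $2g$ components of $h$ and $h'$. If $F$ has degree $d$ and all other choices are fixed, then $F(h\tau h')$ is a phase of degree $d$ in any one component. So we may replace the components, one at a time, by networks with error $\eps/(4g)$. After padding with trivial layers, the networks on the disjoint sets $V_j$ combine into a single network for $h$, and similarly for $h'$. The total error is at most $\eps$, and the total depth is $2(73\cdot12d+1)+1$.
\end{proof}

\section{Counting and domination}\label{sec:main}

We now return to $\Omega=S_{n_1}\times\dots\times S_{n_r}$, with the uniform distribution.

\begin{lem}\label{lem:phase}
Fix $d$. Given a rational-valued function $f$ of degree at most $d$ on $\Omega$, with input length $L$, we can compute $\E\,\ee(f)$ with error at most $\eps$ in time $(L/\eps)^{O_d(1)}$.
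\end{lem}

\begin{proof}
Replace $x_1,\dots,x_r$ in turn by independent networks from Theorem~\ref{thm:network} with error $\eps/(2r)$. When the other permutations are fixed, $\ee(f)$ is a phase of degree $d$ in $x_j$. So its expectation changes by at most $\eps/2$ in total.

Write $x_j=X_1\cdots X_D$, where $X_s$ is generated by the $s$th layer. Then
\[
\one[x_j(i_D)=i_0]=\sum_{i_1,\dots,i_{D-1}}\ \prod_{s=1}^D\one[X_s(i_s)=i_{s-1}].
\]
The $s$th factor depends only on the choice made from one list, namely that of the part containing $i_s$. Substituting this identity into $f$ gives a function of degree at most $dD$ in the independent choices from the lists. Its tables can be computed in time $(L/\eps)^{O_d(1)}$. Now apply Lemma~\ref{lem:product} with error $\eps/2$.
\end{proof}

To pass from phases to thresholds we use a Fourier expansion. Since the coefficients of $f$ are written in binary, there may be exponentially many frequencies. We deal with this by treating the binary digits of the frequency as further variables.

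\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $u:=\theta-f(x)$. Choose $Q=2^s$, with $2\le s=O(L)$, such that $|u|<Q/2$ for all $x$. Consider the indicator of $\{0,\dots,Q/2-1\}$ on $\mathbb{Z}/Q\mathbb{Z}$. Its Fourier coefficient at $t$ is $1/2$ if $t=0$, is $2/(Q(1-\ee(-t/Q)))$ if $t$ is odd, and is zero otherwise. Pairing $t$ with $-t$ gives
\begin{equation}\label{eq:fourier}
\one[u\ge0]=\frac12+\sum_{\substack{0<t<Q/2\\ t\text{ odd}}}w_t\operatorname{Im}\ee\Bigl(\frac{t(2u+1)}{2Q}\Bigr),\qquad w_t:=\frac{2}{Q\sin(\pi t/Q)}.
\end{equation}
Here $0<w_t\le1/t$, and so $\sum_tw_t\le s$.

Let $p$ be the least integer with $2^{1-p}s\le\eps/2$. Put two frequencies in the same class if their binary expansions have the same length and the same $p$ leading digits. (A frequency with at most $p$ digits is in a class of its own.) There are at most $s2^p=O(s^2/\eps)$ classes. Let $t_T$ be the least member of the class $T$. For $t\in T$ we have $t/t_T\le1+2^{1-p}$. As the sine is increasing and concave on $[0,\pi/2]$, it follows that
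\[
w_t\le w_{t_T}\le(1+2^{1-p})w_t.
\]
So replacing each $w_t$ by $w_{t_T}$ changes \eqref{eq:fourier} by at most $\eps/2$. Hence $\Prob(f\le\theta)$ is within $\eps/2$ of
\begin{equation}\label{eq:classes}
\frac12+\sum_T|T|\,w_{t_T}\operatorname{Im}\,\E_{x\in\Omega,\,t\in T}\;\ee\Bigl(\frac{t(2u+1)}{2Q}\Bigr),
\end{equation}
and $\sum_T|T|w_{t_T}\le2s$.

A uniform member of $T$ has the form $t_T+\sum_{j=1}^\ell2^jb_j$ for some $\ell\ge0$, where the $b_j$ are independent uniform bits. Regard each bit as a further factor $S_2$ of $\Omega$. Then $t(2u+1)/(2Q)$ has degree at most $d+1$. So by Lemma~\ref{lem:phase} we can compute each expectation in \eqref{eq:classes} with error at most $\eps/(8s)$. Evaluating the coefficients to sufficient precision, we obtain \eqref{eq:classes} with error at most $\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P(\theta):=\Prob(f\le\theta)$, and let $\hat P(\theta)$ be the estimate given by Theorem~\ref{thm:count} with error $\eps/4$. The algorithm has two steps.

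\smallskip
\emph{Step 1.} Find an integer $\theta$ with $\hat P(\theta-1)<\eps/2\le\hat P(\theta)$. To do this, start with integers $\theta_-<\min f$ and $\theta_+\ge\max f$ of length $O(L)$, and bisect while maintaining $\hat P(\theta_-)<\eps/2\le\hat P(\theta_+)$. This needs $O(L)$ estimates and does not require $\hat P$ to be monotone. We then have $P(\theta-1)<\eps$ and $P(\theta)\ge\eps/4$.

\smallskip
\emph{Step 2.} Fix the $m:=n_1+\dots+n_r$ coordinates one at a time. Once some coordinates have been fixed, the rest of each permutation is a uniform bijection between two sets of equal size. After relabelling, this is again an instance of degree $d$. So for each available value of the next coordinate, we can estimate the conditional probability of $f\le\theta$ with error $\eps/(16m)$. Choose a value with the largest estimate.

\smallskip
Each choice in Step~2 decreases the conditional probability by at most $\eps/(8m)$. At the end it is at least $\eps/8>0$, so the resulting solution $x^*$ satisfies $f(x^*)\le\theta$. As $f$ takes integer values, $\Prob(f<f(x^*))\le P(\theta-1)<\eps$.
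\end{proof}

Corollary~\ref{cor:main} follows by clearing denominators and taking $d=2$ and $\eps=n^{-k}$.

\section{A hardness result}\label{sec:hard}

The statement $\mathrm{FPT}=\mathrm{W}[1]$ is equivalent to the existence of an algorithm which decides whether a graph $G$ contains a clique of size $k$ in time $g(k)|V(G)|^{O(1)}$, for some computable $g$. As in \cite{GKY,KOP}, we pad a hard instance so that its optimal solutions are too numerous to miss.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Suppose that there is a polynomial-time algorithm with the stated ratio. Given $G$ and $k\ge2$, compute $n_0\ge k$ with $h(n_0)>k$. Add isolated vertices to $G$, if necessary, so that its vertex set is $[n]$ with $n\ge n_0$. For $x\in S_n$ put
\[
f(x):=\sum_{1\le i<j\le k}\one[x(i)x(j)\notin E(G)].
\]
This is an instance of QAP with weights in $\{0,1\}$. If $G$ has no clique of size $k$, then $f$ is always positive. Otherwise $f$ vanishes on a proportion at least $n^{-k}>n^{-h(n)}$ of $S_n$, so the algorithm must output a solution of cost zero. Thus we can distinguish the two cases in time $g(k)|V(G)|^{O(1)}$ for a computable $g$.
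\end{proof}

\section{Concluding remarks and an open problem}\label{sec:conc}

The exponents in our running times are very large, even for $d=2$, and we have not tried to optimise them. By the reduction in Section~\ref{sec:hard}, a running time of $L^{O(1)}\eps^{-c}$ for QAP would allow us to find cliques of size $k$ in time $n^{ck+O(1)}$.

The network in Theorem~\ref{thm:network} does not depend on the instance, but the lists constructed in Section~\ref{sec:alg} do. One may ask whether this dependence can be removed. The sets $\{x:f(x)\le\theta\}$ are halfspaces in dimension $n^{O(d)}$. So, by the standard theory of $\eps$-nets, there is a single list of $(n/\eps)^{O_d(1)}$ permutations which contains a solution as in Theorem~\ref{thm:main} for every instance of degree $d$ on $S_n$. Can such a list be constructed in time $(n/\eps)^{O_d(1)}$?

\begin{thebibliography}{99}

\bibitem{AGMRS} Y.~Alekseev, M.~G\"o\"os, K.~Myasnikov, A.~Riazanov and D.~Sokolov, Sampling permutations with cell probes is hard, arXiv:2512.02724.

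\bibitem{AGK} N.~Alon, G.~Gutin and M.~Krivelevich, Algorithms with large domination ratio, \emph{J. Algorithms} 50 (2004).

\bibitem{BV} A.~Bogdanov and E.~Viola, Pseudorandom bits for polynomials, \emph{SIAM J. Comput.} 39 (2010).

\bibitem{CWS} Y.~Chen, M.~Welling and A.~Smola, Super-samples from kernel herding, \emph{Proc. UAI} (2010).

\bibitem{CP} A.~\'Custi\'c and A.~P.~Punnen, Average value of solutions of the bipartite quadratic assignment problem and linkages to domination analysis, arXiv:1512.02709.

\bibitem{DS} A.~De and R.~A.~Servedio, Efficient deterministic approximate counting for low-degree polynomial threshold functions, \emph{Proc. STOC} (2014), arXiv:1311.7178.

\bibitem{Dia} P.~Diaconis, \emph{Group representations in probability and statistics}, Institute of Mathematical Statistics, 1988.

\bibitem{DSh} P.~Diaconis and M.~Shahshahani, Generating a random permutation with random transpositions, \emph{Z. Wahrsch. Verw. Gebiete} 57 (1981).

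\bibitem{GP} F.~Glover and A.~P.~Punnen, The travelling salesman problem: new solvable cases and linkages with the development of approximation algorithms, \emph{J. Oper. Res. Soc.} 48 (1997).

\bibitem{GKM} P.~Gopalan, A.~Klivans, R.~Meka, D.~\v{S}tefankovi\v{c}, S.~Vempala and E.~Vigoda, An FPTAS for \#Knapsack and related counting problems, \emph{Proc. FOCS} (2011).

\bibitem{GKY} G.~Gutin, A.~Koller and A.~Yeo, Note on upper bounds for TSP domination number, \emph{Algorithmic Oper. Res.} 1 (2006).

\bibitem{GY01} G.~Gutin and A.~Yeo, TSP tour domination and Hamilton cycle decompositions of regular digraphs, \emph{Oper. Res. Lett.} 28 (2001).

\bibitem{GY02} G.~Gutin and A.~Yeo, Polynomial approximation algorithms for the TSP and the QAP with a factorial domination number, \emph{Discrete Appl. Math.} 119 (2002).

\bibitem{Has} J.~H\aa stad, The square lattice shuffle, \emph{Random Structures Algorithms} 29 (2006).

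\bibitem{Hil} D.~Hilbert, Beweis f\"ur die Darstellbarkeit der ganzen Zahlen durch eine feste Anzahl $n$-ter Potenzen (Waringsches Problem), \emph{Math. Ann.} 67 (1909).

\bibitem{HLW} S.~Hoory, N.~Linial and A.~Wigderson, Expander graphs and their applications, \emph{Bull. Amer. Math. Soc.} 43 (2006).

\bibitem{KNR} E.~Kaplan, M.~Naor and O.~Reingold, Derandomized constructions of $k$-wise (almost) independent permutations, \emph{Algorithmica} 55 (2009).

\bibitem{Kas} M.~Kassabov, Symmetric groups and expander graphs, \emph{Invent. Math.} 170 (2007).

\bibitem{KO} D.~K\"uhn and D.~Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments, \emph{Adv. Math.} 237 (2013).

\bibitem{KOP} D.~K\"uhn, D.~Osthus and V.~Patel, A domination algorithm for $\{0,1\}$-instances of the travelling salesman problem, arXiv:1401.4931.

\bibitem{KPSXZ} M.~Kundu, F.~Panolan, S.~Saurabh, J.~Xue and M.~Zehavi, After ETH: foundations of subexponential parameterized algorithms, arXiv:2612.03668.

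\bibitem{Lov} S.~Lovett, Unconditional pseudorandom generators for low-degree polynomials, \emph{Theory Comput.} 5 (2009).

\bibitem{MZ} R.~Meka and D.~Zuckerman, Pseudorandom generators for polynomial threshold functions, \emph{SIAM J. Comput.} 42 (2013).

\bibitem{RV} E.~Rozenman and S.~Vadhan, Derandomized squaring of graphs, \emph{Proc. RANDOM} (2005).

\bibitem{Sag} B.~E.~Sagan, \emph{The symmetric group}, second edition, Springer, 2001.

\bibitem{Vio} E.~Viola, The sum of $d$ small-bias generators fools polynomials of degree $d$, \emph{Comput. Complexity} 18 (2009).

\bibitem{YZ} Y.~Yin and X.~Zhang, Deterministic approximate counting beyond bounded degree, arXiv:2611.41741.

\end{thebibliography}

\end{document}
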